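\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Gb}{\mathcal{G}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\PERF}{\mathsf{Perf}}
\newcommand{\DQCOH}{\mathsf{D}_{\mathrm{qc}}}
\newcommand{\DSUP}[1]{\mathsf{D}_{\mathrm{qc},#1}}
\newcommand{\DCOH}{\mathsf{D}^b_{\mathrm{coh}}}
\newcommand{\RG}{\mathsf{R}\Gamma}
\newcommand{\LC}[1]{\underline{\Gamma}_{#1}}
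\newcommand{\SPB}{\mathrm{Sp}^{\mathrm{Bal}}}
\newcommand{\tensor}{\otimes}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\supph}{supph}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\at}{at}

\title{The Balmer spectrum of a stack with arbitrary stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  Let $X$ be an algebraic stack of finite type over a field of
  characteristic zero. We prove that the Balmer spectrum of
  $\PERF(X)$ is fibred over $|X|$, with fibres the homogeneous spectra
  of the cohomology rings of the residual gerbes, provided that
  $H^1(G,\Orb_G)$ is finite-dimensional for every stabilizer $G$. The
  condition is sharp: every other algebraic group is a stabilizer of
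  a stack in which two different points carry the same prime. We also
  realize the space of invariant subvarieties of any family of vector
  fields on a smooth affine variety as an open subset of the Balmer
  spectrum of a stack.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a quasi-compact and quasi-separated scheme. By Thomason's
classification of thick $\tensor$-ideals \cite{Tho97}, the Balmer
spectrum \cite{Bal05} of $\PERF(X)$ is the topological space $|X|$.

Hall \cite{Hal16} extended this to tame stacks with separated
diagonal. Hall--Rydh \cite[Thm.~C]{HR17b} extended it to stacks of
finite cohomological dimension that satisfy the \emph{Thomason
  condition}, which asks that $\DQCOH(X)$ be compactly generated and
that closed subsets with quasi-compact complement be supports of
perfect complexes. When the cohomological dimension is infinite, the
cohomology of the stabilizers contributes further primes. These were
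found for finite groups and finite group schemes in
\cite{BCR97,FP07,BBIKP}, and for stacks with a finite locally free
cover by an affine scheme by Lau \cite{Lau23,Lau26}.

All of these answers have the same form. For $x\in|X|$, let
$\iota_x\colon\Gb_x\to X$ be the residual gerbe, and set
\[
  S_x=\spec^h H^*(\Gb_x,\Orb),\qquad S(X)=\coprod_{x\in|X|}S_x,
\]
where $\spec^h$ is the space of homogeneous primes. In each case the
points of $\SPB(\PERF(X))$ are the elements of $S(X)$. One is led to
ask whether this holds for every algebraic stack. In this article we
show that it does not, and we determine, in characteristic zero,
exactly which stabilizer groups are responsible.

From now on, stacks are of finite type over a field $k$ of
characteristic zero. For $P\in\PERF(X)$, let $\Supp(P)\subseteq S(X)$
be the set of pairs $(x,\fp)$ such that $\fp$ contains the annihilator
of $\Ext^*(\iota_x^*P,\iota_x^*P)$. By Proposition \ref{P:gerbe},
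there is a map
\[
  \sigma_X\colon S(X)\to\SPB(\PERF(X)),\qquad
  s\mapsto\{P : s\notin\Supp(P)\}.
\]
Our first result needs no hypothesis on the stabilizers.

\begin{theorem}\label{T:surj}
  Let $X$ be an algebraic stack of finite type over $k$. Then
  $\sigma_X$ is surjective. In particular, a perfect complex $P$ lies
  in the thick $\tensor$-ideal generated by a perfect complex $Q$ if
  and only if $\Supp(P)\subseteq\Supp(Q)$.
\end{theorem}

The next two theorems form the main result.

\begin{theorem}\label{T:main}
  Let $X$ be an algebraic stack of finite type over $k$. Assume that
  $H^1(G,\Orb_G)$ is finite-dimensional for the stabilizer $G$ of
  every geometric point. Then $\sigma_X$ is bijective, the resulting
  map $\SPB(\PERF(X))\to|X|$ is continuous, and $\sigma_X$ maps $S_x$
  homeomorphically onto the fibre over $x$. The same holds, with no
  condition on the stabilizers, if $X$ is a closed substack of a
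  smooth stack.
\end{theorem}

\begin{theorem}\label{T:sharp}
  Let $k$ be algebraically closed and let $G$ be an algebraic group
  with $H^1(G,\Orb_G)$ infinite-dimensional. Then there is an
  algebraic stack $X$ of finite type over $k$, with a closed point $x$
  of stabilizer $G$ and a point $x'\neq x$, such that
  \[
    \sigma_X(S_x)\cap\sigma_X(S_{x'})\neq\emptyset.
  \]
  Moreover, $X$ is a square-zero extension of the quotient stack of a
  representation of~$G$.
\end{theorem}

Thus the Balmer spectrum of a stack need not be fibred over its
underlying space, and it can change under a square-zero extension.

The hypothesis of Theorem \ref{T:main} says that $H^1(G,\Orb_G)=0$ or
that $G^0$ has only constant global functions. The simplest groups
that violate it are $\Ga\times E$ and $\Gm\times E$, where $E$ is an
elliptic curve. Nothing is assumed about singularities, vector bundles
or local quotient presentations. The theorem applies, for instance:
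\begin{itemize}
\item to every stack whose stabilizers are each either affine or
  proper, which includes all separated stacks;
\item to every stack whose stabilizers satisfy $H^1(G,\Orb_G)=0$. Here
  each $S_x$ is a point, the Thomason condition holds (Theorem
  \ref{T:gen}) and $\SPB(\PERF(X))$ is homeomorphic to $|X|$.
\end{itemize}
In general, $S_x$ is the union of a closed point and a finite quotient
of a projective space. The topology of the spectrum in Theorem
\ref{T:main} is generated by the closed sets $\Supp(P)$. We do not
give a closed description of the specializations between the
projective parts of different fibres.

Beyond Theorem \ref{T:main}, the classification of thick
$\tensor$-ideals is a problem of a different kind. A closed subset of
an affine variety is \emph{invariant} under a vector field if its
ideal is stable under the corresponding derivation.

\begin{theorem}\label{T:foliation}
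  Let $v_1,\dots,v_r$ be vector fields on a smooth affine variety $Y$
  and let $E$ be an elliptic curve. There is a square-zero extension
  $X$ of $Y\times B(\Ga\times E)$ such that the thick $\tensor$-ideals
  of $\PERF(X)$ correspond bijectively to the pairs
  $T'\subseteq T\subseteq Y$, where $T$ is a union of closed subsets
  and $T'$ is a union of closed subsets invariant under
  $v_1,\dots,v_r$. In particular, $\SPB(\PERF(X))$ contains a closed
  copy of $Y$ whose complement is the space of irreducible invariant
  subvarieties of $Y$.
\end{theorem}

For $Y=\A^1$ and $v=\partial_z$, this complement is a single point.
For $Y=\A^2$ and $v=x\partial_x+\lambda y\partial_y$, it is infinite
if $\lambda\in\mathbb{Q}$ and has four points otherwise. So a
classification of thick $\tensor$-ideals for all algebraic stacks
would include finding the algebraic solutions of all polynomial
differential equations.

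The reduction to residual gerbes follows the strategy of Lau. The main
difficulty in Theorem \ref{T:main} is to construct perfect complexes
on a singular stack. We make a truncated Koszul complex equivariant
for a unipotent extension of the stabilizer and then take the
cohomology of the unipotent kernel (Lemma \ref{L:point}). We extend
the resulting complexes by adapting Efimov's proof that a dualizable
extension of compactly generated categories is compactly generated
\cite{Efi24} (Lemma \ref{L:extend}). For Theorem \ref{T:foliation}, we
deform a smooth stack in several directions at once. The vanishing of
the obstruction classes then puts a connection on the periodic
cohomology of every perfect complex. This resembles the way
connections arise from the circle action on a derived loop space
\cite{BN12}, although our stacks are not derived.

\subsection*{Assumptions and conventions}
Stacks are quasi-separated, but their diagonals need not be
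separated. All functors between derived categories are derived, and
colimits of complexes are taken in the usual $\infty$-categorical
enhancement. We use \cite{HR17a} for the basic properties of $\DQCOH$,
such as base change and the projection formula for concentrated
morphisms. We write $\supph(P)\subseteq|X|$ for the support of the
cohomology sheaves of $P$. If $Z\subseteq|X|$ is closed, then
$\DSUP{Z}(X)$ and $\PERF_Z(X)$ consist of the complexes with
$\supph\subseteq Z$, and $\LC{Z}\colon\DQCOH(X)\to\DSUP{Z}(X)$ is
local cohomology. The following standard facts will be used freely.
\begin{enumerate}
\item Quasi-coherent sheaves are unions of coherent subsheaves
  \cite[Prop.~15.4]{LMB}, and cohomology commutes with filtered
  colimits of uniformly bounded below complexes. If $Z$ is defined by
  an ideal $I$ and $P$ is bounded below, then
  \begin{equation}\label{E:deligne}
    \varinjlim_n\Hom(\Orb/I^n,P)=H^0(X,\LC{Z}P).
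  \end{equation}
\item Objects of $\DCOH(X\setminus Z)$ extend to $\DCOH(X)$.
\item An integral stack has a dense open substack that is a gerbe over
  an affine variety, and its generic residual gerbe is the limit of
  such substacks \cite[App.~B]{Ryd11}. Perfect complexes and their
  morphisms spread out along limits with affine transition maps.
\item An object of $\DQCOH(X)$ is zero if its fibres at all points are
  zero \cite{Nee92}. An object of $\DCOH(X)$ is perfect if its fibres
  are bounded.
\end{enumerate}

\section{Tensor nilpotence}
Theorem \ref{T:surj} will follow by noetherian induction from the next
result.

\begin{theorem}\label{T:nilp}
  Let $Z\subseteq X$ be a closed substack with complement $U$. A
  morphism in $\PERF(X)$ that is $\tensor$-nilpotent on $Z$ and on $U$
  is $\tensor$-nilpotent.
\end{theorem}
\begin{proof}
  By duality, and after taking a tensor power, we may assume that the
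  morphism is $f\colon\Orb\to P$ and that it vanishes on $Z$ and on
  $U$. Let $I$ be the ideal of $Z$. Since $f|_U=0$, the map $f$ lifts
  to $\LC{Z}P$. By \eqref{E:deligne}, the composition
  $I^n\to\Orb\to P$ is zero for some $n$. Since $f|_Z=0$, the map $f$
  lifts to $I\tensor P$, so $f^{\tensor n}$ lifts to
  $I^n\tensor P^{\tensor n}$. Hence $f^{\tensor(n+1)}$ factors through
  $(I^n\to P)\tensor P^{\tensor n}$, which is zero.
\end{proof}

We will use Balmer's theorem that a $\tensor$-functor from a rigid
$\tensor$-triangulated category that detects $\tensor$-nilpotence is
surjective on spectra \cite[Thm.~1.3]{Bal18}.

\begin{proof}[Proof of Theorem \ref{T:surj}]
  Let $\mathcal{P}$ be a prime of $\PERF(X)$. By Theorem \ref{T:nilp},
  it comes from $X_{\mathrm{red}}$. Let $Z$ be a minimal reduced
  closed substack from which it comes, and let $x$ be a generic point
  of $Z$. If $V\subseteq Z$ is an open neighbourhood of $x$, then
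  $\mathcal{P}$ comes from $V$, by Theorem \ref{T:nilp} and
  minimality. The primes of $\PERF(V)$ over $\mathcal{P}$ thus form a
  non-empty compact Hausdorff space in the constructible topology, so
  they can be chosen compatibly as $V$ varies. Such a choice is a
  prime of $\varinjlim_V\PERF(V)=\PERF(\Gb_x)$. By Proposition
  \ref{P:gerbe}, $\mathcal{P}\in\sigma_X(S_x)$.

  The last assertion follows from \cite[Thm.~4.10]{Bal05}, since all
  thick $\tensor$-ideals of a rigid category are radical.
\end{proof}

\section{Perfect complexes with prescribed support}
We say that $x\in|X|$ is \emph{concentrated} if its geometric
stabilizer $G$ satisfies $H^1(G,\Orb_G)=0$. In the following theorem,
nothing is assumed about the points outside $Z$.

\begin{theorem}\label{T:gen}
  Let $Z\subseteq|X|$ be a closed subset whose points are all
  concentrated.
  \begin{enumerate}
  \item\label{I:gen} $\DSUP{Z}(X)$ is compactly generated by
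    $\PERF_Z(X)$.
  \item\label{I:ext} If $P\in\PERF(X\setminus Z)$, then $P\oplus P[1]$
    extends to a perfect complex on $X$.
  \item\label{I:supp} There is a perfect complex $Q$ with
    $\supph(Q)=Z$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  By Lemma \ref{L:extend}, \eqref{I:gen} implies \eqref{I:ext}. It
  also implies \eqref{I:supp}: for each generic point $z$ of $Z$, some
  object of $\PERF_Z(X)$ has a non-zero map to $\iota_{z*}\Orb$, and
  we take the sum of these objects. We prove \eqref{I:gen} by
  noetherian induction on $Z$.

  The objects of $\PERF_Z(X)$ are compact by Lemma \ref{L:cd}. Let
  $T\in\DSUP{Z}(X)$ satisfy $\RG(X,Q\tensor T)=0$ for all
  $Q\in\PERF_Z(X)$. We must show that $T=0$. By induction,
  $\LC{Z'}T=0$ for every closed $Z'\subsetneq Z$. So we may assume
  that $Z$ is irreducible, and it remains to show that $\iota_z^*T=0$
  at its generic point $z$. Let $V\subseteq X$ be an open substack
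  containing $z$ and $X\setminus Z$. Then $T$ is the pushforward of
  $T|_V$, and \eqref{I:ext} holds for $X\setminus V$. Hence
  \begin{equation}\label{E:orth}
    \RG(V,Q\tensor T)=0\quad\text{for all }Q\in\PERF_{Z\cap V}(V).
  \end{equation}

  Choose $V$ so that $Z_0=(Z\cap V)_{\mathrm{red}}$ is a gerbe over an
  affine variety $B$, with a section over an integral finite \'etale
  cover $B'\to B$. Let $\kappa$ be the function field of $B'$. Then
  $Z_0\times_BB'$ is closed in $V\times_kB'$ and finite over $V$. Its
  fibre over $\spec\kappa$ is a closed substack
  $BG\subseteq V_\kappa$ lying over $z$.

  Let $Q$ be a perfect complex on $V_\kappa$ supported on $BG$. After
  shrinking $B$, and with it $B'$ and $V$, it spreads out to a perfect
  complex $\tilde Q$ on $V\times_kB'$ supported on $Z_0\times_BB'$.
  The pushforward of $\tilde Q$ to $V$ has finite Tor-dimension, since
  $B'$ is flat and affine over $k$. It has coherent cohomology, since
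  the support of $\tilde Q$ is finite over $V$. So it is perfect, and
  \eqref{E:orth} gives $\RG(V\times_kB',\tilde Q\tensor T)=0$. This
  remains true as $B$ shrinks further. By Lemma \ref{L:cd} we may pass
  to the colimit, so $\RG(V_\kappa,Q\tensor T)=0$. Lemma \ref{L:point}
  now gives $T|_{BG}=0$, and so $\iota_z^*T=0$.
\end{proof}

In the next two lemmas, $Z$ is as in Theorem \ref{T:gen}. The first is
a variant of \cite[Thm.~2.1]{HR15}.

\begin{lemma}\label{L:cd}
  The functor $\RG(X,-)$ preserves colimits on $\DSUP{Z}(X)$.
\end{lemma}
\begin{proof}
  Since $\DQCOH(X)$ is left-complete, it is enough to bound uniformly
  the cohomological dimension of the coherent sheaves $F$ supported on
  $Z$. Fix a smooth cover $U\to X$ by an affine scheme. We use
  induction on the dimension of the support of $F|_U$, and we may
  assume that $F$ is a sheaf on an integral closed substack with
  generic point $x$. By Proposition \ref{P:gerbe},
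  $H^i(X,\iota_{x*}\iota_x^*F)$ vanishes when $i$ exceeds the largest
  dimension of a stabilizer of $X$; here $\iota_x$ is the flat map to
  that substack. The cone of $F\to\iota_{x*}\iota_x^*F$ lies in
  degrees $\leq\dim U$, and its cohomology sheaves are unions of
  coherent sheaves with supports of smaller dimension. This gives the
  inductive step.
\end{proof}

The following lemma is our adaptation of Efimov's argument.

\begin{lemma}\label{L:extend}
  Assume that $\PERF_Z(X)$ generates $\DSUP{Z}(X)$. If $P$ is a
  perfect complex on $U=X\setminus Z$, then $P\oplus P[1]$ extends to
  a perfect complex on $X$.
\end{lemma}
\begin{proof}
  Let $j\colon U\to X$ be the inclusion, let $M\in\DCOH(X)$ extend
  $P$, and let $M^\vee=\mathsf{R}\mathcal{H}om(M,\Orb)$. The cone $T$
  of $M\to j_*P$ is a filtered colimit of objects of $\PERF_Z(X)$. The
  identity of $P$ is an element of
  \[
    H^0(U,P^\vee\tensor P)=H^0(X,M^\vee\tensor j_*P).
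  \]
  By Lemma \ref{L:cd}, its image in $H^0(X,M^\vee\tensor T)$ comes
  from $H^0(X,M^\vee\tensor K)$ for some map $K\to T$ with
  $K\in\PERF_Z(X)$. Let $M'=j_*P\times_TK$. There is a distinguished
  triangle
  \[
    M\xrightarrow{\ \alpha\ }M'\to K\to M[1],
  \]
  and the identity of $P$ lifts to some
  $\tau\in H^0(X,M^\vee\tensor M')$. Let $\beta\colon M\to M'$ be the
  morphism defined by $\tau$, and let
  $Q=\cone(\alpha-\beta)\in\DCOH(X)$. Both $\alpha$ and $\beta$
  restrict to the identity of $P$, so $Q|_U\simeq P\oplus P[1]$.

  Let $x$ be a point of $X$ with values in a field. As $K$ is perfect,
  $x^*\alpha$ is an isomorphism on $H^n$ for $n\ll0$. As $x^*\tau$ is
  a finite sum of tensors, $x^*\beta$ has finite rank on total
  cohomology, so it is zero on $H^n$ for $n\ll0$. Thus $x^*Q$ is
  bounded for all $x$, and $Q$ is perfect.
\end{proof}

\begin{lemma}\label{L:point}
  Let $X$ be of finite type over a field $\kappa$ of characteristic
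  zero. Let $BG\subseteq X$ be a closed substack, where $G$ is an
  algebraic group over $\kappa$ with $H^1(G,\Orb_G)=0$. Let
  $T\in\DQCOH(X)$. If $\RG(X,Q\tensor T)=0$ for every perfect complex
  $Q$ supported on $BG$, then $T|_{BG}=0$.
\end{lemma}
\begin{proof}
  We may replace $\kappa$ by a finite extension, since pushforward
  along it preserves perfect complexes. Take a smooth chart with a
  rational point over $BG$, and slice it by lifts of a regular system
  of parameters of the preimage of $BG$. Since $G$ is smooth, this
  gives a smooth morphism $\pi\colon\spec A\to X$ such that the
  preimage of $BG$ is a reduced rational point $V(\fn)$. After
  shrinking, there is a surjection $d\colon F\to\fn$, where $F$ is
  free of rank $\dim\fn/\fn^2$.

  Let $K$ be the Koszul complex of $d$. For $n\gg0$, the subcomplex
  with terms $\fn^{n-j}\wedge^jF$ is acyclic \cite[IV.A.3]{Ser00}. Fix
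  such an $n\geq2$ and let $\bar K$ be the quotient. It is a bounded
  complex of coherent sheaves on $S=\spec A/\fn^n$ that is perfect
  \emph{over $A$}. Let $X_n\subseteq X$ be defined by the $n$th power
  of the ideal of $BG$. Then $S=\pi^{-1}(X_n)$ is a smooth cover of
  $X_n$. Let $R=S\times_{X_n}S$.

  Let $\Gamma_0$ be the automorphism group of $S$ over $X_n$. Every
  endomorphism of $S$ over $X_n$ is invertible, because $S$ is flat
  over $X_n$ and the claim holds over $BG$; the same is true in
  families. So $\Gamma_0$ is the Weil restriction of the smooth scheme
  $R\to S$ along $S\to\spec\kappa$. In particular, it is an algebraic
  group. By infinitesimal lifting, $\Gamma_0\to G$ is surjective, and
  its kernel is an iterated extension of vector groups.

  Let $\Gamma$ be the algebraic group of pairs $(\gamma,\lambda)$,
  where $\gamma\in\Gamma_0$ and $\lambda$ is a $\gamma$-semilinear
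  automorphism of $F/\fn^nF$ that commutes with $d$. The map
  $F/\fn^nF\to\fn/\fn^n$ is a projective cover. By the uniqueness of
  projective covers, $\Gamma\to\Gamma_0$ is surjective. The elements
  of its kernel are congruent to the identity modulo $\fn$. Hence
  $\Gamma\to G$ is surjective with unipotent kernel, and it is smooth
  since the characteristic is zero. By construction, $\bar K$ is
  $\Gamma$-equivariant.

  Let $g\colon[S/\Gamma]\to X_n\to X$ be the induced morphism. The
  evaluation map $\Gamma\times S\to R$ is a morphism of smooth
  $S$-schemes with closed fibre $\Gamma\to G$, so it is smooth and
  surjective. Therefore
  \[
    [S/\Gamma]\times_X\spec A=[R/\Gamma]=B_S\Uu,
  \]
  where $\Uu\subseteq\Gamma_S$ is the stabilizer of the diagonal
  section of $R$. This is a smooth affine group scheme with unipotent
  closed fibre. Its de Rham complex over $S$ is an equivariant
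  resolution of $\Orb_S$ by flat modules, because this is true of the
  closed fibre, which is an affine space. Consequently, for a bounded
  complex $C$ of representations of $\Uu$, the complex
  $\RG(B_S\Uu,C)$ has a finite filtration with quotients
  $\wedge^j(\Lie\Uu)^\vee\tensor C[-j]$. In particular, $g$ is
  concentrated.

  For a finite-dimensional representation $V$ of $\Gamma$, let
  $Q_V=g_*(\bar K\tensor V)$. Since $\Lie\Uu$ is free over $\Orb_S$,
  the complex $\pi^*Q_V$ is a finite extension of shifts of
  $\bar K\simeq K$. So $Q_V$ is perfect, and it is supported on $BG$.

  Let $C\in\DQCOH(B\Gamma)$ be the pushforward of
  $\bar K\tensor g^*T$. Its underlying complex of vector spaces is
  $K\tensor_A\pi^*T$. By the projection formula,
  \[
    \RG(B\Gamma,V\tensor C)=\RG(X,Q_V\tensor T)=0
  \]
  for all $V$. The stack $BG$ has finite cohomological dimension by
  Proposition \ref{P:gerbe}, and hence so does $B\Gamma$. Thus
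  $\RG(B\Gamma,M\tensor C)=0$ for every bounded
  $M\in\DQCOH(B\Gamma)$. Taking for $M$ the pushforward of $\Orb$
  along $\spec\kappa\to B\Gamma$, we find that $K\tensor_A\pi^*T=0$.
  Since $A/\fn$ is a summand of $K\tensor_AA/\fn$, the fibre of
  $\pi^*T$ at $\fn$ is zero.
\end{proof}

\section{The Balmer spectrum}
We will prove a local form of Theorem \ref{T:main}. Applied to a
closed point, it is the exact converse of Theorem \ref{T:sharp}.

\begin{theorem}\label{T:local}
  Let $Z\subseteq|X|$ be closed. Assume either that $H^1(G,\Orb_G)$ is
  finite-dimensional for the stabilizer $G$ of every geometric point
  of $Z$, or that $X$ is a closed substack of a smooth stack.
  \begin{enumerate}
  \item\label{I:full} There is a $K\in\PERF(X)$ with
    $\Supp(K)=\coprod_{x\in Z}S_x$.
  \item\label{I:zeta} If $x\in Z$ and $\zeta\in H^d(\Gb_x,\Orb)$ with
    $d$ even, then there is a $Q\in\PERF(X)$ with
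    $\Supp(Q)\cap S_x=V(\zeta)$.
  \end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
  By Theorem \ref{T:surj}, $\sigma_X$ is surjective. By Theorem
  \ref{T:local}\eqref{I:full}, the sets $\sigma_X(S_x)$ are disjoint
  and the map to $|X|$ is continuous. The sets $V(\zeta)$ generate the
  closed sets of $S_x$, which is a $T_0$-space. By Theorem
  \ref{T:local}\eqref{I:zeta}, the continuous map $\sigma_X|_{S_x}$ is
  therefore an embedding.
\end{proof}

To prove Theorem \ref{T:local}, we need to know what $X$ looks like
near the points of $Z$ that are not concentrated. Let $I^{\mathrm{sm}}$
be the open locus where the inertia $I_X\to X$ is smooth, and let
$X^\circ\subseteq X$ be its preimage under the identity section.

\begin{lemma}\label{L:gerby}
  The open substack $X^\circ$ is a gerbe $q\colon X^\circ\to Y$ over a
  stack with finite stabilizers. It contains every point whose
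  geometric stabilizer $G$ has $G^0$ anti-affine.
\end{lemma}
\begin{proof}
  The multiplication $I^{\mathrm{sm}}\times_XI^{\mathrm{sm}}\to I_X$
  is smooth: it is the open immersion $(g,h)\mapsto(g,gh)$ into
  $I^{\mathrm{sm}}\times_XI_X$, followed by the second projection. Its
  image therefore lies in $I^{\mathrm{sm}}$. So $I^{\mathrm{sm}}$ is a
  smooth open subgroup of the inertia of $X^\circ$, and we let $Y$ be
  the rigidification \cite[Thm.~A.1]{AOV08}.

  For the second claim we may extend $k$ and shrink $X$, and so assume
  that the point is a closed substack $BG$. Take $\spec A\to X$ and
  $\fn$ as in the proof of Lemma \ref{L:point}. Let
  $s,t\colon R\to\spec A$ be the associated groupoid, with identity
  section $e$. Let $R_n$ be the connected component of
  $s^{-1}(V(\fn^n))=t^{-1}(V(\fn^n))$ containing $e$. It is flat over
  $A/\fn^n$ via $s$, and its closed fibre $G^0$ has only constant
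  functions. Comparing lengths, we see that
  $s^*\colon A/\fn^n\to\Gamma(R_n,\Orb)$ is bijective. Its inverse is
  $e^*$, so $t^*=s^*$ on $R_n$. As $n$ is arbitrary, Krull's
  intersection theorem shows that $s=t$ near $e(\fn)$. So the inertia
  agrees with $R$ near that point, and is smooth there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
  We begin with the first hypothesis. Let $Z_1=Z\setminus X^\circ$. By
  Lemma \ref{L:gerby} and Appendix \ref{A:gerbes}, the points of $Z_1$
  are concentrated. A perfect complex $P$ on $X^\circ$ that is
  supported on $Z$ extends by zero to $X\setminus Z_1$. Then
  $P\oplus P[1]$ extends to an object of $\PERF_Z(X)$, by Theorem
  \ref{T:gen}. Note that Theorem \ref{T:gen} also applies to every
  closed subset of $|Y|=|X^\circ|$.

  For \eqref{I:full}, choose $K_Y\in\PERF(Y)$ with
  $\supph(K_Y)=Z\cap X^\circ$. A non-zero perfect complex on a
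  residual gerbe of $Y$ generates the unit ideal, so $\Supp(q^*K_Y)$
  is the union of the $S_x$ with $x\in Z\cap X^\circ$. Extend
  $q^*K_Y\oplus q^*K_Y[1]$ to $X$ and add a perfect complex with
  $\supph$ equal to $Z_1$. Since $S_x$ is a point for $x\in Z_1$, this
  proves \eqref{I:full}.

  Assertion \eqref{I:zeta} is trivial if $x$ is concentrated. So
  assume that the identity component of its stabilizer is
  anti-affine. By the first paragraph, we may assume that $X=X^\circ$
  and that $Z$ is the reduced closure of $x$, with ideal $I$. Let
  $K=q^*K_Y$ be as above and let $F=K^\vee\tensor K$. By
  \eqref{E:deligne}, the unit $\Orb\to F$ factors through a map
  $a\colon\Orb/I^n\to F$. After increasing $n$, \eqref{E:deligne} also
  shows that the two compositions
  \[
    \Orb/I^n\xrightarrow{\ a\ }F\to F\tensor\Orb_Z
    \qquad\text{and}\qquad
    \Orb/I^n\to\Orb_Z\to F\tensor\Orb_Z
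  \]
  agree. By Proposition \ref{P:gerbe}, sheaves on $\Gb_x$ have no odd
  cohomology. Hence $\varinjlim_VH^{d+1}(V,I/I^n)=0$, where $V$ runs
  over the open neighbourhoods of $x$. So $\zeta$ lifts to
  $H^d(V,\Orb/I^n)$ for some $V$. Applying $a$, we obtain a morphism
  $\phi\colon K|_V\to K|_V[d]$ that restricts to multiplication by
  $\zeta$ on $\Gb_x$.

  Let $Z'=|Y|\setminus q(V)$ and $C=q_*K[d]$. By adjunction, $\phi$ is
  a morphism $K_Y\to C$ over $q(V)$. The obstruction to extending it
  to $Y$ is a morphism $K_Y\to\LC{Z'}C[1]$. By Theorem \ref{T:gen},
  this factors through an object $K''$ of $\PERF_{Z'}(Y)$. If $K'$ is
  the fibre of $K_Y\to K''$, then $\phi$ extends to a morphism
  $q^*K'\to K[d]$. Its cone is the required complex.

  Under the second hypothesis, we may assume that $X$ itself is
  smooth, so that $\PERF(X)=\DCOH(X)$. For \eqref{I:full}, take
  $K=\Orb_Z$: if $x\in Z$, then $\Orb$ is a retract of
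  $\iota_x^*\Orb_Z$. For \eqref{I:zeta}, let $i\colon Z\to X$ be the
  reduced closure of $x$. Bounded coherent complexes extend, so we may
  shrink $X$ around $x$. Thus we may assume that $Z$ is smooth, with
  conormal bundle $\mathcal{N}$, and that $\zeta$ is defined on $Z$.
  Let $F=\cone(\zeta)^\vee\tensor\cone(\zeta)$ and $Q=i_*F$. Then
  $i^*Q$ has a finite filtration with quotients
  $F\tensor\wedge^j\mathcal{N}[j]$, so
  $\Supp(Q)\cap S_x\subseteq V(\zeta)$. The unit $\Orb_Z\to F$ is
  non-zero at each prime in the support of $F$, and it factors through
  $i^*Q$. This gives the other inclusion.
\end{proof}

\section{Thickenings and vector fields}
Let $N$ be an anti-affine group over $k$, and let $u$ be a non-zero
element of
\[
  W=H^1(N,\Orb_N)=H^2(BN,\Orb).
\]
It classifies a central extension $N_u$ of $N$ by $\Ga$. Let $C$ be
$\Ga$ or $\Gm$, and let $\partial$ be the standard generator of
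$\Lie C$. Over $k[t]/(t^2)$ we have a homomorphism
$w\mapsto\exp(tw\partial)$ from $\Ga$ to $C$, given by $tw$ or by
$1+tw$. Define
\[
  \Ee(C,u)=(C\times N_u)\big/\{(\exp(tw\partial),w) : w\in\Ga\}.
\]
This is a smooth group scheme over $k[t]/(t^2)$. It is an extension of
$N$ by $C$, and its closed fibre is $C\times N$.

Let $v_1,\dots,v_r$ be vector fields on a smooth affine variety $Y$,
and let
\[
  \Lambda=k[s_1,\dots,s_r,t]/(s_1,\dots,s_r,t)^2.
\]
Let $a\in\Ga$ act on the functions on $Y_\Lambda$ by
$1+a\sum_is_iv_i$, and let $N_u$ act trivially. Since $s_it=0$, this
action of $\Ga\times N_u$ descends to $\Ee(\Ga,u)_\Lambda$. Define
\[
  X(Y,v,u)=[Y_\Lambda/\Ee(\Ga,u)_\Lambda].
\]
This is a flat deformation of $Y\times B\Ga\times BN$ over $\Lambda$.

We will use Atiyah classes; see \cite{HT10}, and \cite{Kuh23} for
stacks. Let $X_1$ be a flat deformation of a smooth stack $X_0$ over
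the dual numbers, with Kodaira--Spencer class
$\theta\colon L_{X_0}\to\Orb[1]$. If $P$ is the restriction of a
perfect complex on $X_1$, then the composition
\begin{equation}\label{E:obs}
  P\xrightarrow{\ \at\ }P\tensor L_{X_0}[1]
  \xrightarrow{\ \theta\ }P[2]
\end{equation}
is zero. Indeed, $\at$ factors through $P\tensor L_{X_1}|_{X_0}[1]$ by
functoriality, and $\theta$ vanishes on $L_{X_1}|_{X_0}$. If
$X_0=Y\times BC\times BN$, then
\[
  L_{X_0}=\Omega_Y\oplus(\Lie C)^\vee[-1]\oplus(\Lie N)^\vee[-1].
\]
Contracting $\at$ with $\partial$ gives the infinitesimal action
$e\colon P\to P$ of $C$. Contracting it with a vector field $v$ gives
the boundary map $\at_v$ of the triangle $P\to J_vP\to P\to P[1]$ of
first jets along $v$.

\begin{lemma}\label{L:ue}
  If a perfect complex $P$ on $Y\times BC\times BN$ extends to
  $Y\times B\Ee(C,u)$, then $ue=0$ in $\Ext^2(P,P)$.
\end{lemma}
\begin{proof}
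  The stack $Y\times B\Ee(C,u)$ is the $C$-gerbe of class
  $\exp(-tu\partial)$ over the trivial deformation of $Y\times BN$.
  Its Kodaira--Spencer class is therefore
  $\pm u\tensor\partial\in H^2(X_0,\Orb)\tensor\Lie C$. Now apply
  \eqref{E:obs}.
\end{proof}

\begin{lemma}\label{L:connection}
  Let $P$ be a perfect complex on $Y\times B\Ga\times BN$ that extends
  to $X(Y,v,u)$, and let $M=H^*(Y\times BN,P)[u^{-1}]$. For each $i$,
  there is a $k$-linear map $\nabla_i\colon M\to M$ such that
  \[
    \nabla_i(fm)=f\nabla_i(m)+v_i(f)m
    \qquad\text{for all }f\in\Gamma(Y,\Orb_Y),\ m\in M.
  \]
\end{lemma}
\begin{proof}
  Let $\varepsilon\in H^1(B\Ga,\Orb)$ be the class of the identity
  homomorphism. In the direction of $s_i$, the group is constant, and
  its trivial action on $Y$ is deformed by the cocycle
  $a\mapsto av_i$. So the Kodaira--Spencer class in this direction is
  $\pm\varepsilon\tensor v_i$. By \eqref{E:obs},
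  $\varepsilon\at_{v_i}=0$.

  Let $\bar P$ be the pullback of $P$ to $Y\times BN$. Since
  $\Ga$-cohomology is the fibre of the infinitesimal action, there is
  an exact sequence
  \[
    \Ext^1(\bar P,\bar P)\xrightarrow{\ [e,-]\ }\Ext^1(\bar P,\bar P)
    \to\Ext^2(P,P),
  \]
  whose second map sends $\at_{v_i}(\bar P)$ to
  $\pm\varepsilon\at_{v_i}(P)$. Hence $\at_{v_i}(\bar P)=eb-be$ for
  some $b$. The class $u$ is central, and $ue=0$ by Lemma \ref{L:ue}.
  So $u\at_{v_i}(\bar P)=0$, and $u\colon\bar P[-2]\to\bar P$ lifts to
  $J_{v_i}\bar P$. On taking cohomology and inverting $u$, we obtain
  an $\Orb_Y$-linear splitting of the jet sequence
  $0\to M\to J_{v_i}M\to M\to0$. Such a splitting is the same as a map
  $\nabla_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:foliation}]
  Take $N=E$, so that $H^*(BE,\Orb)=k[u]$, and let $X=X(Y,v,u)$. By
  Proposition \ref{P:gerbe}, each $S_y$ consists of a closed point and
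  a generic point. So the support of $P\in\PERF(X)$ is a pair of
  subsets $Z'(P)\subseteq Z(P)$ of $Y$. Here $Z(P)=\supph(P)$, and
  $Z'(P)$ is the set of $y$ with
  $H^*(BE_{\kappa(y)},P)[u^{-1}]\neq0$.

  Let $M$ be as in Lemma \ref{L:connection}. It is finitely generated
  over $\Gamma(Y,\Orb_Y)[u^{\pm1}]$. By Nakayama's lemma, applied to
  each member of a regular system of parameters at $y$ in turn, $Z'(P)$
  is the support of $M$ in $Y$. If $fM=0$, then
  $v_i(f)m=\nabla_i(fm)-f\nabla_i(m)=0$ for all $m$. So the
  annihilator of $M$ is stable under the $v_i$. In characteristic
  zero, the same is then true of its radical and of its minimal
  primes. Thus $Z'(P)$ is closed and invariant.

  Conversely, let $Z\subseteq Y$ be closed and reduced. If $Z$ is
  invariant, then $\Orb_Z\tensor_k\Lambda$ is an equivariant sheaf on
  $Y_\Lambda$. It is perfect because $Y$ is smooth, and its support is
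  $(Z,Z)$. If $Z$ is arbitrary, then Theorem \ref{T:gen} gives a
  perfect complex $P'$ on $[Y_\Lambda/\Ga]$ with $\supph(P')=Z$. The
  morphism
  \[
    p\colon[Y_\Lambda/\Ga]\times BN_u\to X
  \]
  is a $\Ga$-gerbe, so $p_*$ preserves perfect complexes and commutes
  with base change. The class $u$ vanishes on $BN_u$. Hence $p_*P'$
  has support $(Z,\emptyset)$.

  To a thick $\tensor$-ideal $\mathcal{I}$ we attach the unions $T$
  and $T'$ of the sets $Z(P)$ and $Z'(P)$ with $P\in\mathcal{I}$. The
  complexes just constructed show that every pair in the statement
  occurs. Suppose that $Z(P)\subseteq T$ and $Z'(P)\subseteq T'$.
  These two closed sets have finitely many generic points, so
  $\Supp(P)\subseteq\Supp(Q)$ for some $Q\in\mathcal{I}$. By Theorem
  \ref{T:surj}, $P\in\mathcal{I}$. So the pair determines
  $\mathcal{I}$.

  Finally, the closed points of the $S_y$ give a copy of $Y$ in the
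  spectrum. It is closed, being the support of a complex of type
  $(Y,\emptyset)$. The generic point of $S_y$ gives the prime
  $\{P : y\notin Z'(P)\}$. This prime determines, and is determined
  by, the smallest invariant closed subset containing $y$, which is
  irreducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
  We use the notation $N$, $W$, $H$ and $A$ of Appendix
  \ref{A:gerbes}. By hypothesis, $W\neq0$ and $\dim H>0$. Let
  $\omega=H^1(A,\Orb_A)^\vee$, which is a representation of $G/G^0$.
  The tautological class in $H^2(BG^0,\omega)$ is invariant, so it
  defines an extension $\tilde G$ of $G$ by the vector group $\omega$.
  The preimage $\tilde N$ of $N$ is generated by $\omega$ and the
  largest anti-affine subgroup of $\tilde G$, so it is central in
  $\tilde G^0$. Choose $\ell\in\omega^\vee$ with non-zero image
  $u\in W$. Then $N_u=\tilde N/\ker\ell$.

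  The largest connected affine subgroup of $\tilde G$ surjects onto
  $H^0$. Let $\fh=\Hom(\omega,\Lie\tilde G)$. We now choose a
  homomorphism $C\to\tilde G$, a representation $V$ of $H$, and a
  $\tilde G$-stable closed subscheme $Z\subseteq V\times\fh$.
  \begin{enumerate}
  \item[(a)] If $H^0$ is not unipotent, take $C=\Gm$ with non-trivial
    image in $H$, and take $V$ with a vector $y\neq0$ of weight $m>0$.
    Let $Z$ be the union of $V\times0$ and the first-order
    neighbourhood of the origin in $V\times\fh$.
  \item[(b)] If $H^0$ is unipotent, take a surjection
    $\chi\colon H^0\to\Ga$, and take $C=\Ga$ splitting it. Translating
    $\chi$ to each component of $H$ gives a function $f$ with
    $f(ha)=f(h)+a$ for $a\in C$. Let $V$ be a finite-dimensional
    subrepresentation of the right regular representation of $H$ that
    contains $1$ and $f$. Let $Z$ be the first-order neighbourhood of
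    the line $(k\cdot1)\times0$ in $V\times\fh$.
  \end{enumerate}
  Let $(v,\varphi)$ be a point of $Z$ with values in a $k$-algebra,
  and let $w\in\omega$. Any product of two coordinates of $\varphi$ is
  zero, so $\exp\varphi(w)\in\tilde G$ is defined. By the choice of
  $Z$, it fixes $(v,\varphi)$, and so does $w$. Thus
  $w\mapsto w\cdot\exp\varphi(w)$ is a $\tilde G$-equivariant closed
  embedding of $\omega\times Z$ as a subgroup of the stabilizer. Let
  $X$ be the rigidification of $[Z/\tilde G]$ along this subgroup
  \cite[Thm.~A.1]{AOV08}. It is a square-zero extension of $[V/G]$ in
  case (a), and of $\A^1\times BG$ in case (b). Let $x$ be the origin.

  Every $c\in Z(k)$ gives a morphism $BN\to X$. The complexes $P$ for
  which $H^*(BN,P|_c)$ is a torsion module over $\Sym W$ form a prime
  $\mathcal{P}_c$, and $\mathcal{P}_c\in\sigma_X(S_c)$. It remains to
  find $c\neq0$ with $\mathcal{P}_c=\mathcal{P}_0$.

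  In case (a), consider the map
  \[
    Z_1=\spec k[z,t]/(t^2,tz)\to Z,\qquad
    (z,t)\mapsto(z^my,\ t\ell\tensor\partial).
  \]
  It is equivariant for $\Gm\times\tilde N$, and after rigidification
  it gives a morphism $[Z_1/\Ee(\Gm,u)]\to X$. Pull $P\in\PERF(X)$
  back along it, and write $P|_0=\bigoplus_jP_j$ for the weight
  decomposition. The locus $z=0$ is $B\Ee(\Gm,u)$, and $e$ acts on
  $P_j$ as $j$. By Lemma \ref{L:ue}, $u$ kills $P_j$ for $j\neq0$. The
  locus $t=0$ is $[\A^1/\Gm]\times BN$, so $P|_y$ has a finite
  filtration in $\PERF(BN)$ with quotients $P_j$. Hence
  \[
    H^*(BN,P|_y)[u^{-1}]\cong H^*(BN,P|_0)[u^{-1}],
  \]
  and $\mathcal{P}_y=\mathcal{P}_0$.

  In case (b), the map
  $(z,s,t)\mapsto(z\cdot1+sf,\ t\ell\tensor\partial)$ gives in the
  same way a morphism $X(\A^1,\partial_z,u)\to X$. Let $M$ and
  $\nabla$ be attached to the pullback of $P$ by Lemma
  \ref{L:connection}, and let $c\in k$. The $(z-c)$-power torsion of
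  $M$ is stable under $\nabla$. It is killed by a single power of
  $z-c$, since $M$ is finitely generated over
  $k[z]\tensor(\Sym W)[u^{-1}]$. Its annihilator in $k[z]$ is
  therefore non-zero and stable under $\partial_z$, so this torsion is
  zero. It follows that $H^*(BN,P|_c)[u^{-1}]=M/(z-c)M$ and that its
  rank over $\Sym W$ is the generic rank of $M$. Hence
  $\mathcal{P}_c$ does not depend on $c$.
\end{proof}

The phenomenon does not depend on nilpotents, and it occurs in a
familiar moduli problem.

\begin{example}
  Let $E$ be an elliptic curve. Let $X$ be the stack of triples
  consisting of an $E$-torsor, a line bundle of degree zero on it, and
  a section of that line bundle. Then $X$ is reduced, and it has two
  smooth components, which meet along $B(\Gm\times E)$. On the first,
  the line bundle is trivial; this component is
  $[\A^1/\Gm]\times BE$. On the second, the section is zero; this
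  component is the classifying stack of the universal extension of $E$
  by $\Gm$ over $\operatorname{Pic}^0(E)$. The tangent space of
  $\operatorname{Pic}^0(E)$ at the origin is $H^1(E,\Orb_E)$, so to
  first order this extension is $\Ee(\Gm,u)$. The argument of case (a)
  applies. Thus the points $(E,\Orb_E,0)$ and $(E,\Orb_E,1)$ carry a
  common prime. By Theorem \ref{T:main}, $X$ is not a closed substack
  of any smooth stack of finite type.
\end{example}

\appendix
\section{Gerbes over a field}\label{A:gerbes}
Let $G$ be an algebraic group over a field $\kappa$ of characteristic
zero. We recall some structure theory from \cite{Bri17}. A group is
\emph{anti-affine} if its global functions are constant. There is a
largest anti-affine subgroup $N\subseteq G$. It is connected and
central in $G^0$, and $H=G/N$ is affine. The largest connected affine
subgroup of $G$ and $N$ together generate $G^0$, and the quotient of
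$G^0$ by the former is an abelian variety $A$.

Let $W=H^1(N,\Orb_N)$. By \cite{Bri13}, we have
$H^*(N,\Orb_N)=\wedge^*W$, the restriction $H^1(A,\Orb_A)\to W$ is
surjective, and $H^1(G,\Orb_G)$ is free of rank $\dim W$ over
$\Gamma(H,\Orb_H)$. Hence $H^1(G,\Orb_G)$ vanishes if and only if
$W=0$, and it is finite-dimensional if and only if $W=0$ or $G^0=N$.

For the statement about cohomological dimension below, compare
\cite[Thm.~B]{HR15}.

\begin{proposition}\label{P:gerbe}
  Let $\Gb$ be a gerbe of finite type over $\kappa$, with geometric
  stabilizer $G$.
  \begin{enumerate}
  \item\label{I:rho} Balmer's comparison map \cite{Bal10}
    \[
      \rho\colon\SPB(\PERF(\Gb))\to\spec^hH^*(\Gb,\Orb)
    \]
    is a homeomorphism. It takes the support of $P$ to the zero set of
    the annihilator of $\Ext^*(P,P)$.
  \item\label{I:sym} We have $H^*(BN,\Orb)=\Sym W$, with $W$ in degree
    $2$. For a suitable finite extension of $\kappa$ over which $\Gb$
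    is neutral, the map $BN\to\Gb$ exhibits $\spec^hH^*(\Gb,\Orb)$ as
    the quotient of $\spec^h\Sym W$ by a finite group. If $\Gb=BG$
    with $G$ connected, then it induces a homeomorphism.
  \item\label{I:cd} Let $F$ be a quasi-coherent sheaf on $\Gb$. If
    $W=0$, then $H^i(\Gb,F)=0$ for $i>\dim G$. If $G^0=N$, then
    $H^i(\Gb,F)=0$ for odd $i$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  The spectral sequence of the cover $\spec\kappa\to BN$ has as its
  second page the cohomology of the cobar complex of $\wedge^*W$. This
  is $\Sym W$, with $W$ in total degree $2$, so the spectral sequence
  degenerates and $H^*(BN,\Orb)=\Sym W$. All representations of $N$
  are trivial, so $\PERF(BN)$ is generated by its unit. The graded
  endomorphism ring of the unit is even, noetherian and regular. By
  \cite[Thm.~1.1]{DS16}, $\rho$ is a homeomorphism for $BN$.

  Next, let $\Gb=BG$ with $G$ connected. The morphism
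  $p\colon BN\to BG$ is a base change of $\spec\kappa\to BH$. So the
  fibre $J$ of $\Orb\to p_*\Orb$ is pulled back from $BH$, where it is
  a representation placed in degree $1$. The category of
  representations of $H$ has global dimension at most $\dim H$. Hence
  $J^{\tensor n}\to\Orb$ is zero for $n>\dim H$. If
  $f\colon\Orb\to P$ satisfies $p^*f=0$, then $f$ lifts to
  $J\tensor P$, and so $f^{\tensor n}=0$. Thus $p^*$ detects
  $\tensor$-nilpotence, and it is surjective on spectra. In
  particular, the kernel of $H^*(BG,\Orb)\to\Sym W$ consists of
  nilpotent elements. This map is surjective, because its composition
  with $H^*(BA,\Orb)\to H^*(BG,\Orb)$ is. Consider the maps
  \[
    \SPB(\PERF(BN))\to\SPB(\PERF(BG))
    \xrightarrow{\ \rho\ }\spec^hH^*(BG,\Orb).
  \]
  The composition is a homeomorphism and the first map is surjective,
  so both are homeomorphisms.

  In general, $\Gb$ has a finite \'etale Galois cover of the form
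  $\Gb'=BG^0$, over a finite extension of $\kappa$. Let $\Pi$ be its
  group. Pullback to $\Gb'$ is faithful, so it induces a surjective
  and $\Pi$-invariant map of spectra. Also
  $H^*(\Gb,\Orb)=H^*(\Gb',\Orb)^\Pi$, so $\spec^hH^*(\Gb,\Orb)$ is the
  topological quotient of $\SPB(\PERF(\Gb'))$ by $\Pi$. It follows
  that $\rho$ is a homeomorphism for $\Gb$. The support of $P$ lies in
  $V(\zeta)$ if and only if $P$ belongs to the ideal generated by
  $\cone(\zeta)$, that is, if and only if $\zeta$ is nilpotent on $P$.
  This proves \eqref{I:rho} and \eqref{I:sym}.

  Finally, $H^*(\Gb,F)$ is a summand of $H^*(\Gb',F)$, which is the
  abutment of a spectral sequence with terms
  $H^*(B(G^0/N),F\tensor\Sym W)$. This gives \eqref{I:cd}.
\end{proof}

\end{document}
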